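# Adaptive estimation of Wasserstein distances between smooth densities

Claude

*Autonomous unpublished manuscript*

Two samples of size $n$ are drawn from $\alpha$-Hölder densities $f$ and $g$ on the torus $\mathbb T^d$, $d\ge3$, both bounded away from zero. We find the exponent of the minimax rate for estimating the Wasserstein distance $W_p(f,g)$, for every $\alpha>0$ and every $1\le p<\infty$. If $p\ne2$, it is $(1+\alpha)/(2\alpha+d)$, the same as for estimating the densities themselves. If $p=2$, it is the strictly larger number

$$\min\Big\{\frac12,\ \frac{2(1+\alpha)}{4\alpha+d},\ \frac{(1+\alpha)(1+2\alpha)}{2\alpha+d}\Big\}.$$

These exponents are attained by estimators that do not depend on $\alpha$.

## 1. Introduction

Bickel and Ritov (1988) discovered that $\int f^2$ can be estimated faster than $f$, even in squared $L^2$ loss. Giné and Nickl (2008) showed that one kernel U-statistic is enough for this, and that its bandwidth can be chosen from the data. Expansions around a preliminary estimator carry the phenomenon over to smooth integral functionals (Birgé and Massart (1995), Kerkyacharian and Picard (1996)). Distances are more delicate, since they are not smooth where they vanish. For $L^p$ norms in Gaussian white noise, Lepski, Nemirovski and Spokoiny (1999) found that the plug-in rate can be improved by a power of $n$ exactly when $p$ is an even integer.

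For Wasserstein distances, the plug-in rate is $n^{-(1+\alpha)/(2\alpha+d)}$, by the results of Niles-Weed and Berthet (2022) on density estimation. Liang (2019) proved that it is optimal for $W_1$ up to a logarithmic factor. Without smoothness, Niles-Weed and Rigollet (2022) gave the lower bound $(n\log n)^{-1/d}$ for all $p$. Manole and Niles-Weed (2024) and Kato and Wang (2026) studied the gain that is possible when the two measures are kept apart. For smooth densities, Manole, Balakrishnan, Niles-Weed and Wasserman (2024) bounded the risk of plug-in estimators of $W_2^2$ by $n^{-2(1+\alpha)/(2\alpha+d)}\vee n^{-1/2}$. This does not improve the worst-case rate for $W_2$ itself, because $f$ and $g$ may be close. To our knowledge, the minimax exponent for $W_p$ between smooth densities has not been determined for any $p>1$.

We determine it for all finite $p$, and the answer differs from that for $L^p$ norms in two ways. First, the even integers $4,6,\dots$ are not exceptional: the plug-in exponent can be improved *only* for $p=2$ (Theorem 1). Second, the exponent for $p=2$ is not always the one suggested by the local approximation of $W_2^2$ by a quadratic functional (Theorem 2). That approximation gives $2(1+\alpha)/(4\alpha+d)$, which we prove to be the exact rate if $d\ge5$ and $\alpha\ge1/2$. For rougher densities there is a second obstruction. If $f$ and $g$ share a fine oscillation, the transport cost depends on how well a small displacement keeps the two copies in phase, and that displacement cannot be learned accurately enough. Theorem 3 shows that adaptation to $\alpha$ costs nothing in the exponent. Outside Part II of Theorem 2, our bounds match only up to factors $n^{o(1)}$.

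Several of our tools are borrowed. The lower bounds use priors with matching moments, as in Lepski, Nemirovski and Spokoiny (1999). The estimator is a Taylor expansion with sample splitting (Nemirovski (2000)), whose higher terms are truncated jointly in their frequencies, as in Kerkyacharian and Picard (1996) and Robins, Li, Tchetgen and van der Vaart (2008). The new points are a non-polynomiality property of negative Sobolev norms, bounds on all derivatives of the transport cost, and an estimator of $W_2^2$ whose error is proportional to the unknown $W_2$.

## 2. Basic setup

Throughout, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $d\ge3$, and $W_p$ refers to the geodesic distance. For $\alpha>0$ and $L>1$, let $\mathcal F_\alpha(L)$ be the set of densities $f\ge1/L$ with $\|f\|_{C^\alpha}\le L$, the Hölder norm being normalized by $\|1\|_{C^\alpha}=1$. We observe independent samples of size $n$ from $f$ and $g$, with empirical measures $f_n$ and $g_n$. Set

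$$R_n(p,\alpha)=\inf_{\hat W}\ \sup_{f,g\in\mathcal F_\alpha(L)}E|\hat W-W_p(f,g)|.$$

Constants in $\lesssim$ and $\asymp$ do not depend on $n$, $f$ or $g$, and $n$ is always taken large enough. We write $p'=p/(p-1)$. For $v$ of mean zero, put $Jv=\nabla\Delta^{-1}v$ and $\|v\|_{-1}=\|Jv\|_2$.

We need two facts on optimal transport. If $f,g\ge\kappa>0$ and $f-g=\operatorname{div}V$, the Benamou–Brenier formula applied to the segment from $f$ to $g$ gives

$$W_p(f,g)\le\kappa^{-1/p'}\|V\|_p; \tag{1}$$

see Peyre (2018) and Niles-Weed and Berthet (2022). Next, let $f,g\in\mathcal F_s(L)$ with $s\notin\mathbb N$. There is a unique periodic $u$ of mean zero such that $|x|^2/2+u$ is convex and $T=\mathrm{id}+\nabla u$ pushes $f$ forward to $g$. This map is optimal for $W_2$, and

$$g(T)\det DT=f,\qquad\|u\|_{C^{2+s}}\le C,\qquad C^{-1}I\le DT\le CI, \tag{2}$$

where $C=C(s,L,d)$. This is Caffarelli's regularity theory on the torus; see Cordero-Erausquin (1999) and Section 2.2 of Manole et al. (2024).

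Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $S_\lambda$ be the Fourier multiplier $\chi(|z|/\lambda)$, $z\in\mathbb Z^d$, and let $P_\lambda=S_\lambda-S_{\lambda/2}$. A function has *degree* at most $\lambda$ if its spectrum lies in $\{|z|\le\lambda\}$. The operators $S_\lambda$ are uniformly bounded on $C^\alpha$, and for $f\in\mathcal F_\alpha(L)$,

$$\|f-S_\lambda f\|_\infty+\lambda\|J(f-S_\lambda f)\|_\infty\lesssim\lambda^{-\alpha}. \tag{3}$$

Let $\lambda_0$ be the largest power of two below $n^{1/(2\alpha+d)}$. The kernel of $JS_{\lambda_0}$ has supremum $O(\lambda_0^{d-1})$ and squared $L^2$ norm $O(\lambda_0^{d-2})$. Bernstein's exponential inequality on a grid of $O(\lambda_0^d)$ points therefore shows that, for each $\tau>0$,

$$\|JS_{\lambda_0}(f_n-f)\|_\infty\le n^\tau\lambda_0^{-1-\alpha}\quad\text{with probability }1-O(n^{-2}). \tag{4}$$

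For the lower bounds, fix an integer $m\ge2$ and define two probability measures on $[0,1]$ by

$$\nu_i=\tfrac12\delta_0+2^{-m}\sum_{l\equiv i\ (\mathrm{mod}\ 2)}\binom ml\delta_{l/m},\qquad i=0,1.$$

Their difference is a multiple of an $m$th finite difference. Hence their moments of order less than $m$ agree and, for smooth $G$,

$$\int G\,d(\nu_0-\nu_1)=(-2m)^{-m}G^{(m)}(t')\quad\text{for some }t'\in[0,1]. \tag{5}$$

With a small constant $c>0$, put

$$h=n^{-m/(2m\alpha+(m-1)d)},\qquad a=ch^\alpha. \tag{6}$$

**Lemma 1.** *Let $g$ and $f_t=f_0+\sum_{j\le N}t_j\psi_j$, $t\in[0,1]^N$, belong to $\mathcal F_\alpha(L)$. Assume that $f_0\ge1/2$, that $N\le Ch^{-d}$, and that the $\psi_j$ have disjoint supports, mean zero and $\int\psi_j^2\le Ca^2h^d$. Suppose there are two intervals at distance $r_n$ such that $W_p(f_t,g)$ lies in the $i$th one with $\nu_i^N$-probability tending to one, $i=0,1$. If $c$ is small enough in terms of $C$ and $m$, then $R_n(p,\alpha)\gtrsim r_n$.*

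**Proof.** Replace the sample from $f_t$ by a Poisson process of intensity $2nf_t$, which has at least $n$ points with probability tending to one. Its restrictions to the supports of the $\psi_j$ are independent. On the $j$th support, the likelihood ratios with respect to $t_j=0$ satisfy $E_0\mathcal L_t\mathcal L_{t'}=e^{tt's}$, where $s=2n\int\psi_j^2/f_0\le4Cc^2h^{d/m}$. Both mixed likelihood ratios are at least $1/2$, because of the atom at zero. So the $\chi^2$ divergence between the two mixtures on this support is at most

$$2\sum_k\frac{s^k}{k!}\Big(\int t^k\,d(\nu_0-\nu_1)\Big)^2\le2s^m.$$

The total divergence is at most $\exp\{2C(4Cc^2)^m\}-1$, which is small. Hence no test separates the mixtures, whereas an estimator with risk $o(r_n)$ would. $\square$

## 3. Estimation of $W_p(f,g)$ for $p\ne2$

**Theorem 1.** *Let $1\le p<\infty$, $p\ne2$, and $\alpha>0$. Then*

$$R_n(p,\alpha)=n^{-\gamma_p(\alpha)+o(1)},\qquad\gamma_p(\alpha)=\frac{1+\alpha}{2\alpha+d}.$$

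*The lower bound holds even if $g$ is known to be uniform.*

**Proof.** For the upper bound, use $W_p(S_{\lambda_0}f_n,S_{\lambda_0}g_n)$, or $0$ if one of the two functions is not positive. By (3) and (4) with $\tau$ small, both are bounded below with probability $1-O(n^{-2})$. By (1) and the triangle inequality, the risk is $O(n^\tau\lambda_0^{-1-\alpha})$.

For the lower bound we linearize $W_p$. If $b$ is the divergence of a field in $C_c^\infty(\mathbb R^d)$, set

$$\|b\|_*=\inf\{\|V\|_p:V\in C_c^\infty(\mathbb R^d;\mathbb R^d),\ \operatorname{div}V=b\}.$$

For $p>1$ we have

$$\|b\|_*^p=\sup_{\varphi\in C_c^\infty}\Big\{p\int\varphi b-(p-1)\int|\nabla\varphi|^{p'}\Big\}. \tag{7}$$

This follows from the Hahn–Banach theorem. Indeed, a field in $L^{p'}$ that annihilates all divergence-free test fields is a gradient $\nabla\varphi$. Such a gradient is an $L^{p'}$ limit of gradients of test functions: subtract from $\varphi$ its mean on $\{R<|x|<2R\}$, cut off there using Poincaré's inequality, and mollify.

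**Lemma 2.** *If $p\ne2$, there are $b_0,b_1$ such that $\Phi(t)=\|b_0+tb_1\|_*^p$ is not a polynomial on $\mathbb R$.*

**Proof.** Let $|x_1|=2$. Let $V_1\ne0$ be a smooth field, radial about $x_1$ and pointing outwards, supported in an annulus inside the ball $B(x_1,1/4)$. Put $b_1=\operatorname{div}V_1$. If $p$ is not an even integer, take $b_0=0$, so that $\Phi(t)=|t|^p\|b_1\|_*^p$.

Now let $p\ge4$ be even. Let $V_0$ be smooth, radial about $0$, supported in an annulus, and equal to $x/|x|^d$ for $1\le|x|\le3$. Then $b_0=\operatorname{div}V_0$ vanishes on $B(x_1,1)$. Since the fields are radial, $|V_i|^{p-2}V_i=\nabla\varphi_i$ for test functions $\varphi_i$, with $\varphi_1$ supported in $B(x_1,1/4)$. Every $V$ with $\operatorname{div}V=b_0+tb_1$ satisfies

$$\int\nabla\varphi_1\cdot V=\int\nabla\varphi_1\cdot(V-V_0)=t\|V_1\|_p^p. \tag{8}$$

By Hölder's inequality, $\Phi(t)\ge t^p\|V_1\|_p^p$.

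On $B(x_1,1)$, Poincaré's lemma gives $V_0=\operatorname{div}\Omega$ with $\Omega$ an antisymmetric matrix field. Let $\zeta$ be a cutoff supported in that ball and equal to one on $B(x_1,1/4)$. The field $\tilde V_0=V_0-\operatorname{div}(\zeta\Omega)$ has divergence $b_0$ and vanishes on the support of $V_1$. Thus $\Phi(t)\le\|\tilde V_0\|_p^p+t^p\|V_1\|_p^p$. If $\Phi$ were a polynomial, $\Phi(t)-t^p\|V_1\|_p^p$ would be a bounded polynomial, so that

$$\Phi(t)=\Phi(0)+t^p\|V_1\|_p^p. \tag{9}$$

On the other hand, convexity of $s\mapsto s^{p/2}$ gives

$$|V|^p\ge|V_0|^p+p\nabla\varphi_0\cdot(V-V_0)+\tfrac p2|V_0|^{p-2}|V-V_0|^2.$$

The middle term integrates to $-pt\int\varphi_0b_1$. The last one integrates to at least $c't^2$ with $c'>0$, by (8) and because $|V_0|$ is bounded below on the support of $\varphi_1$. Hence $\Phi(0)=\|V_0\|_p^p$ and $\Phi(t)+\Phi(-t)\ge2\Phi(0)+2c't^2$. This contradicts (9) for small $t$. $\square$

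Fix $m$. As $\Phi$ is continuous and not a polynomial, one of its $m$th differences is nonzero. After an affine change of $t$, we may assume that $\int\Phi\,d\nu_0\ne\int\Phi\,d\nu_1$. Let $\kappa$ be a quarter of the distance between these two numbers, and write $b_t=b_0+tb_1$ for the family so obtained.

Suppose first that $p>1$. For each of the finitely many atoms $t$ of $\nu_0+\nu_1$, choose a field $V_t$ and a function $\varphi_t$ that attain $\Phi(t)$ within $\kappa$, in the definition of $\|b_t\|_*^p$ and in (7), respectively. All the supports lie inside a cube of some side $K$ centred at $0$. Place $N\sim(Kh)^{-d}$ disjoint cubes of side $Kh$ in $\mathbb T^d$, with centres $x_j$, and set

$$g=1,\qquad f_t=1+a\sum_jb_{t_j}\Big(\frac{\cdot-x_j}h\Big).$$

These densities are in $\mathcal F_\alpha(L)$ for small $c$. Put $\bar W=W_p(f_t,1)/(ah)$. Applying (1) to $ah\sum_jV_{t_j}((\cdot-x_j)/h)$ gives

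$$\bar W^p\le h^d\sum_j(\Phi(t_j)+\kappa)+o(1).$$

For the converse, let $\varphi=h\sum_j\varphi_{t_j}((\cdot-x_j)/h)$ and $q=\min(p,2)$. Since $|\nabla\varphi|\lesssim1$ and $|D^2\varphi|\lesssim1/h$,

$$\varphi(y)-\varphi(x)\le|\nabla\varphi(x)||y-x|+Ch^{1-q}|y-x|^q.$$

Integrate this against an optimal coupling in which $x$ is uniform, and divide by $ah$:

$$h^d\sum_j\int\varphi_{t_j}b_{t_j}\le\|\nabla\varphi\|_{p'}\bar W+O(a^{q-1}).$$

Young's inequality and the choice of $\varphi_t$ now yield

$$\bar W^p\ge h^d\sum_j(\Phi(t_j)-\kappa)-o(1).$$

If $p=1$, the same two bounds hold. In that case $b_t$ is a multiple of $\operatorname{div}V_1$. We take for $\varphi_t$ a radial 1-Lipschitz test function of slope $\pm1$ on the support of $V_1$, and use Kantorovich duality.

By the law of large numbers, under $\nu_i^N$ the variable $\bar W^p$ lies within $K^{-d}\kappa+o_P(1)$ of $K^{-d}\int\Phi\,d\nu_i$. Lemma 1 gives $R_n(p,\alpha)\gtrsim h^{1+\alpha}$. Finally, the exponent of $h$ in (6) tends to $1/(2\alpha+d)$ as $m\to\infty$. $\square$

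**Remark 1.** On the line, $\|b\|_*$ is the $L^p$ norm of a primitive of $b$, so $\|b\|_*^p$ is a polynomial for every even $p$. It is the possibility of rerouting mass around a ball that singles out $p=2$ in higher dimensions.

## 4. Estimation of $W_2(f,g)$

**Theorem 2.** *Let $\alpha>0$ and*

$$\gamma_2(\alpha)=\min\Big\{\frac12,\ \frac{2(1+\alpha)}{4\alpha+d},\ \frac{(1+\alpha)(1+2\alpha)}{2\alpha+d}\Big\}.$$

I. *We have $R_n(2,\alpha)=n^{-\gamma_2(\alpha)+o(1)}$.*

II. *The following rates are exact:*

(a) *if $d\ge5$ and $8\alpha^2+2\alpha d>d$, in particular if $\alpha\ge1/2$, then $R_n(2,\alpha)\asymp n^{-2(1+\alpha)/(4\alpha+d)}$;*

(b) *if $d=3$ and $\alpha>(\sqrt2-1)/2$, then $R_n(2,\alpha)\asymp n^{-1/2}$.*

**Proof of the lower bounds.** Comparing $f=1$ with $f=1+cn^{-1/2}\cos(2\pi x_1)$, for $g=1$, gives the bound $n^{-1/2}$. The other two bounds come from one radial construction.

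Let $\zeta$ be smooth, supported in $(0,1)$ and equal to one on $[1/4,3/4]$. Let $B\not\equiv0$ be smooth and supported in $[1/3,2/3]$, with $0\le B\le1$. Take $h$ and $a$ as in (6), and either $\eta=0$ or $\eta=c(ah)^\alpha$. On $[0,1]$, define

$$Q(s)=s^{1/d}+a\eta\,\zeta(s)\sin(s/a),\qquad H=Q^{-1},\qquad H_t=H+taB(H).$$

The radial law on the unit ball under which $|x|$ has distribution function $H_t$ has density

$$q_t(r)=\frac{H_t'(r)}{dr^{d-1}}=q_0(r)\big(1+taB'(H(r))\big)$$

relative to the uniform law. This density equals one near $r=0$ and $r=1$.

The $k$th derivative of $Q(s)-s^{1/d}$ is $O(\eta a^{1-k})$. By repeated differentiation of $H(Q(s))=s$, so is that of $H(r)-r^d$. Therefore $q_t(r)=1+taB'(r^d)+E_t(r)$ with $\|E_t^{(k)}\|_\infty\lesssim\eta a^{-k}$.

Place $N\asymp h^{-d}$ disjoint balls $B(x_j,h)$ in the torus. On the $j$th ball put $f_t=q_{t_j}(|\cdot-x_j|/h)$ and $g=q_0(|\cdot-x_j|/h)$. Outside the balls put $f_t=g=1$. Then

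$$\|f_t-1\|_{C^\alpha}\lesssim ah^{-\alpha}+\eta(ah)^{-\alpha}\le2c,$$

so these densities are in $\mathcal F_\alpha(L)$ for small $c$.

Consider the map that acts in each rescaled ball by $r\mapsto Q(H_{t_j}(r))$ and is the identity elsewhere. It pushes $f_t$ to $g$ and is the gradient of a convex function, so it is optimal. With $v_d$ the volume of the unit ball,

$$W_2^2(f_t,g)=v_dh^{d+2}\sum_jG(t_j),\qquad G(t)=\int_0^1\big(Q(H_t(r))-r\big)^2\,dH_t(r)\lesssim a^2.$$

Expand the square and integrate the cross term by parts. If $\Psi'=Q$, then $G(t)$ equals $2\int_0^1\Psi(H_t(r))\,dr$ plus an affine function of $t$. Substituting $r=Q(s)$, we get

$$G^{(m)}(t)=2a^m\int Q^{(m-1)}\big(s+taB(s)\big)B(s)^mQ'(s)\,ds. \tag{10}$$

First take $\eta=0$ and $m=2$. Then $G''\asymp a^2$. By (5), the means of $W_2^2$ under the two priors differ by order $h^2a^2$, while its standard deviations are $O(h^{2+d/2}a^2)$. Since $W_2\lesssim ha$, Lemma 1 gives $R_n\gtrsim ha\asymp n^{-2(1+\alpha)/(4\alpha+d)}$.

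Next take $\eta=c(ah)^\alpha\asymp a^{1+\alpha}$ and an even $m>4+2\alpha$. On the range of integration in (10),

$$Q^{(m-1)}(s+taB)=\pm\eta a^{2-m}\cos(s/a+tB)+O(1),\qquad Q'(s)=\tfrac1ds^{1/d-1}+\eta\cos(s/a),$$

where the sign depends only on $m$. Integrals of smooth compactly supported functions against $e^{is/a}$ or $e^{2is/a}$ are $O(a^m)$. Consequently,

$$G^{(m)}(t)=\pm a^2\eta^2\int\cos(tB)B^m\,ds+O(a^m),$$

which is of exact order $a^2\eta^2$, uniformly in $t\in[0,1]$. The means of $W_2^2$ thus differ by order $h^2a^2\eta^2$.

We may assume that $(1+\alpha)(1+2\alpha)/(2\alpha+d)<1/2$. Then $4\alpha(1+\alpha)<d$, so $h^{d/2}=o(\eta^2)$ and the standard deviations are again negligible. Lemma 1 gives $R_n\gtrsim ha\eta^2\asymp h^{(1+\alpha)(1+2\alpha)}$, and we let $m\to\infty$. $\square$

For the upper bounds we use the coordinates $e=f-g$ and $g$, and write

$$F(e,g)=W_2^2(g+e,g).$$

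A *direction* is a pair $v=(v',v'')$ of smooth functions of mean zero, which perturb $e$ and $g$, respectively. The norm of a pair is the sum of the norms of its components. Given $\mu\ge4$ and $0<\tau<1$, call $v$ *admissible* if $v''$ has degree at most $2\mu$, and set

$$\|v\|_{(\mu)}=\|v\|_{C^\tau}+\mu\|Jv\|_{C^\tau}.$$

The following two lemmas are proved at the end of the section.

**Lemma 3.** *Let $g+e$ and $g$ be smooth members of $\mathcal F_\tau(L)$. Then $F(e,g)\asymp\|e\|_{-1}^2$. If, in addition, $g$ has degree at most $2\mu$ and $v_1,\dots,v_m$ are admissible, $m\ge2$, then*

$$|D^mF(e,g)[v_1,\dots,v_m]|\le C\|v_1\|_{-1}\|v_2\|_{-1}\prod_{i\ge3}\|v_i\|_{(\mu)},$$

*where $C$ depends only on $m,\tau,L$ and $d$.*

**Lemma 4.** *Let $g+e$ and $g$ be smooth members of $\mathcal F_s(L)$, $s\notin\mathbb N$. If $k$ is smooth with spectrum in $\{|z|\ge\mu\}$, then*

$$|DF(e,g)[(0,k)]|\lesssim\|e\|_{-1}\,\mu^{-1-s}\|k\|_\infty.$$

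**Remark 2.** Lemma 4 plays the part of the convolution bound on the bias in Giné and Nickl (2008). If a fine oscillation is removed from *both* densities, the smoothness counts twice in the resulting error. This is the source of the factor $1+2\alpha$ in $\gamma_2$.

**Proof of the upper bounds.** Fix $0<\tau<\alpha/(4(2\alpha+d))$ and an integer $M\ge1+1/\tau$. Let $\Lambda$ be the largest power of two below $n^{2/(4\alpha+d)}$. Let $\mu$ be the largest power of two not exceeding $\min(\Lambda,n^{-4\tau}\lambda_0^{1+\alpha})$, so that $\lambda_0\le\mu\le\Lambda$. Define

$$\omega(\lambda)=\frac1n\Big(\sum_{0<|z|\le2\lambda}|z|^{-4}\Big)^{1/2},\qquad\rho=\omega(\Lambda)^{1/2}+n^{4\tau}\mu^{-1-2\alpha}.$$

The order of $n\omega(\lambda)$ is $\lambda^{d/2-2}$ if $d\ge5$, $\sqrt{\log\lambda}$ if $d=4$, and $1$ if $d=3$. In particular, $n^{-1/2}+\Lambda^{-1-\alpha}\lesssim\rho$.

We will construct an estimator with risk $O(\rho)$. Letting $\tau\to0$ then proves Part I. In Part II, the third term in $\gamma_2$ is strictly larger than the minimum, so $\rho\asymp\omega(\Lambda)^{1/2}$ for small $\tau$, as required.

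*Smoothing.* Put

$$e_*=S_\Lambda e,\qquad g_*=S_\mu g,\qquad w=F(e_*,g_*)^{1/2},\qquad\delta=\|e_*\|_{-1}.$$

By Lemma 3, $w\asymp\delta$. By (1) and (3), replacing $(f,g)$ by $(S_\Lambda f,S_\Lambda g)$ changes $W_2$ by $O(\Lambda^{-1-\alpha})$. Now apply Lemma 4 along the segment from $(e_*,g_*)$ to $(e_*,S_\Lambda g)$, with $k=S_\Lambda g-S_\mu g$ and a noninteger $s\in(\alpha-\tau,\alpha)$. It gives $|F(e_*,S_\Lambda g)-w^2|\lesssim\delta n^\tau\mu^{-1-2\alpha}$. Hence

$$|W_2(f,g)-w|\lesssim\rho, \tag{11}$$

and it suffices to estimate $w$.

*The pilot.* Split each sample into $M+1$ groups of size $\lfloor n/(M+1)\rfloor$, with empirical measures $f_n^{(i)}$ and $g_n^{(i)}$, $0\le i\le M$. Put $\hat g=S_{\lambda_0}g_n^{(0)}$. Let $\hat e$ minimize $\|\tilde e\|_{-1}$ among the functions $\tilde e$ of mean zero and degree at most $2\lambda_0$ that satisfy

$$\big\|J\big(\tilde e-S_{\lambda_0}(f_n^{(0)}-g_n^{(0)})\big)\big\|_\infty\le2n^\tau\lambda_0^{-1-\alpha}.$$

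If $\hat g$ or $\hat g+\hat e$ is not positive, the final estimator is $0$.

From now on we condition on group $0$ and assume that the inequality in (4) holds for both of its samples. This fails with probability $O(n^{-2})$, which is harmless because our estimator is bounded. Then $S_{\lambda_0}e$ is one of the competitors for $\hat e$, so

$$\|\hat e\|_{-1}\le\delta. \tag{12}$$

Moreover, by Bernstein's inequality for trigonometric polynomials, $\hat g$ and $\hat g+\hat e$ lie in $\mathcal F_\tau(L')$ for a constant $L'$.

Let $\mathcal H=\{\lambda_0,2\lambda_0,\dots,\Lambda\}$ and write $y=(e_*-\hat e,g_*-\hat g)=\sum_{\lambda\in\mathcal H}y_\lambda$, where

$$y_{\lambda_0}=(S_{\lambda_0}e-\hat e,\ S_{\lambda_0}g-\hat g),\qquad y_\lambda=(P_\lambda e,\ 1_{\{\lambda\le\mu\}}P_\lambda g)\quad(\lambda>\lambda_0).$$

By (3), (4) and (12),

$$\|y'_\lambda\|_{-1}\le2\delta,\qquad\|y_\lambda\|_{-1}\lesssim n^\tau\lambda^{-1-\alpha},\qquad\|y_\lambda\|_{(\mu)}\lesssim\beta(\lambda):=n^{2\tau}(\lambda^{-\alpha}+\mu\lambda^{-1-\alpha}). \tag{13}$$

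The function $\beta$ is decreasing, and

$$\beta(\lambda)\lesssim n^{-2\tau}(\lambda_0/\lambda)^{1+\alpha}\quad(\lambda\le\mu),\qquad\beta(\lambda)\lesssim n^{2\tau}\lambda^{-\alpha}\lesssim n^{-2\tau}\quad(\lambda>\mu). \tag{14}$$

All derivatives of $F$ below are taken at $(\hat e,\hat g)$, unless a point is indicated. By Lemma 3 and Taylor's formula,

$$w^2=F(\hat e,\hat g)+\sum_{m=1}^M\frac1{m!}D^mF[y,\dots,y]+O(1/n), \tag{15}$$

because $\|y\|_{(\mu)}\lesssim n^{-\tau}$.

*Estimators of $w^2$.* Let $\hat y_\lambda^{(i)}$ be obtained from $y_\lambda$ by substituting $f_n^{(i)}$ and $g_n^{(i)}$ for $f$ and $g$. Put $\hat y^{(i)}=\sum_\lambda\hat y^{(i)}_\lambda$. For $m\ge3$ and a tuple in $\mathcal H^m$ with decreasing rearrangement $\lambda_1\ge\dots\ge\lambda_m$, set

$$\Theta=\prod_{i\ge3}\frac{\lambda_i}{\lambda_0},\qquad\sigma=\omega(\lambda_2)\,\Theta^{\alpha+d/2}.$$

For $r>0$, let $\mathcal A_m(r)$ be the set of tuples for which

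$$\lambda_3\le\mu,\qquad\lambda_2\Theta\le\Lambda,\qquad\sigma\le r^2.$$

The parameter $r$ is a trial upper bound for $w$. Define

$$\hat F_r=F(\hat e,\hat g)+DF[\hat y^{(1)}]+\tfrac12D^2F[\hat y^{(1)},\hat y^{(2)}]+\sum_{m=3}^M\frac1{m!}\sum_{\mathcal A_m(r)}D^mF[\hat y^{(1)}_{\lambda_1},\dots,\hat y^{(m)}_{\lambda_m}].$$

Let $\mathcal R$ be the set of integer powers of two in $[\rho,2d]$. We claim that

$$Z:=1+\max_{r\in\mathcal R,\ r\ge w}\frac{|\hat F_r-w^2|}{\rho r}\quad\text{satisfies}\quad EZ^2\lesssim1. \tag{16}$$

*Bounds near the diagonal.* Let $v_1,\dots,v_m$ be admissible, with $\|v_i'\|_{-1}\lesssim\delta$ and $\|v_i\|_{(\mu)}\lesssim\beta_i$, where $\beta_1\le\dots\le\beta_m\lesssim1$. Then, for any admissible $v$,

$$|D^mF[v_1,\dots,v_m]|\lesssim\delta^2\prod_{i\ge3}\beta_i,\qquad|D^mF[v,v_2,\dots,v_m]|\lesssim\delta\|v\|_{-1}\prod_{i\ge3}\beta_i. \tag{17}$$

To prove this, split each $v_i$ into $(v_i',0)$ and $(0,v_i'')$. If two arguments are of the first kind, put them in the first two places of Lemma 3.

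Otherwise we use that $F(0,g)=0$ and $DF(0,g)=0$ for every $g$. If exactly one argument is of the first kind, the derivative vanishes at $(0,\hat g)$. Its value at $(\hat e,\hat g)$ is therefore the integral of $D^{m+1}F(s\hat e,\hat g)$ over $s\in[0,1]$, with the extra argument $(\hat e,0)$. If no argument is of the first kind, the second-order Taylor formula supplies two such extra arguments. In both cases, Lemma 3 and (12) give the first bound in (17).

The second bound is proved in the same way. Here $v$ takes the first place in Lemma 3, and the second place goes to some $(v_i',0)$ or to $(\hat e,0)$.

*Variances.* The errors $\xi_\lambda^{(i)}=\hat y_\lambda^{(i)}-y_\lambda$ are centred and independent for different $i$. As $f$ and $g$ are bounded, their covariance operators on $L^2$ are at most $C/n$ times the identity. The same is true of $\hat y^{(i)}-y$.

Let $\xi$ and $\tilde\xi$ be two independent errors, with $\tilde\xi$ of degree at most $2\lambda$. If $b$ is a bilinear form with $|b(v,\tilde v)|\le\|v\|_{-1}\|\tilde v\|_{-1}$, then

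$$E\,b(\xi,\tilde\xi)^2\lesssim\omega(\lambda)^2. \tag{18}$$

Indeed, in the Fourier basis $b$ has entries $m_{z\tilde z}/(|z||\tilde z|)$, where the rows and columns of $(m_{z\tilde z})$ are bounded in $\ell^2$. The left side of (18) is at most $Cn^{-2}$ times the sum of the squared entries with $|\tilde z|\le2\lambda$. In this sum,

$$|z|^{-2}|\tilde z|^{-2}\le|\tilde z|^{-4}+|z|^{-4}1_{\{|z|\le2\lambda\}},$$

and (18) follows.

By (17) and (18), the terms of orders one and two in $\hat F_r$ estimate those in (15) with $L^2$ error $O(\delta n^{-1/2}+\omega(\Lambda))=O(\rho\delta+\rho^2)$. These terms do not depend on $r$. For $r\ge\max(w,\rho)$ we have $\delta\lesssim r$, so their contribution to $Z$ is bounded in $L^2$.

Now fix such an $r$ and a tuple $\lambda_1\ge\dots\ge\lambda_m$ with $m\ge3$. We show that its contribution to $\hat F_r-w^2$ is $O(n^{-\tau}\rho r)$ in $L^2$. Write $\Pi=\prod_{i\ge3}\beta(\lambda_i)$. By (14) and the order of $\omega$,

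$$\Pi\lesssim n^{-2\tau}\Theta^{-1-\alpha}\ \text{ if }\lambda_3\le\mu,\qquad\Theta^{-2-2\alpha}\sigma\lesssim\omega(\Lambda)\le\rho^2\ \text{ if }\lambda_2\Theta\le\Lambda. \tag{19}$$

Suppose that the tuple belongs to $\mathcal A_m(r)$. Its error is a sum, over nonempty sets $I\subset\{1,\dots,m\}$, of the derivative evaluated at $\xi^{(i)}_{\lambda_i}$ for $i\in I$ and at $y_{\lambda_i}$ for $i\notin I$. If $|I|=1$, then (17) bounds the standard deviation by $Cn^{-2\tau}\delta n^{-1/2}$.

If $|I|\ge2$, let $j<j'$ be the two smallest elements of $I$. By multilinearity and independence, the second moment depends only on the covariances of the errors. We may therefore replace the errors indexed by $I\setminus\{j,j'\}$ with independent Gaussian trigonometric polynomials having the same covariances. At frequency $\lambda$, such a polynomial has pointwise variance $O(\lambda^d/n)$, and its image under $J$ has pointwise variance $O(\lambda^{d-2}/n)$. The Gaussian maximal inequality on a grid bounds the root mean square of its $\|\cdot\|_{(\mu)}$ norm by $C\beta(\lambda)(\lambda/\lambda_0)^{\alpha+d/2}$.

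Conditionally on these polynomials, apply Lemma 3 with $j$ and $j'$ in the first two places, and then (18). Since $\beta$ decreases, $\omega$ increases and $I\setminus\{j,j'\}\subset\{3,\dots,m\}$, the standard deviation is $O(\sigma\Pi)$. By (19) and $\sigma\le r^2$,

$$\sigma\Pi\lesssim n^{-2\tau}r\,\Theta^{-1-\alpha}\sigma^{1/2}\lesssim n^{-2\tau}\rho r.$$

*Bias.* Suppose that the tuple is not in $\mathcal A_m(r)$. By Lemma 3, (13) and (17), the omitted term is at most a constant times

$$\min\big(r^2,\ n^{2\tau}\lambda_2^{-2-2\alpha}\big)\,\Pi\ \le\ n^\tau r\lambda_2^{-1-\alpha}\,\Pi.$$

There are three cases, in which we use (14) and (19).

- If $\lambda_3>\mu$, the right side is $O(n^{3\tau}r\mu^{-1-2\alpha})$.
- If $\lambda_3\le\mu$ and $\lambda_2\Theta>\Lambda$, the right side is $O(n^{-\tau}r\Lambda^{-1-\alpha})$.
- Otherwise $\sigma>r^2$, and the left side is at most $r\sigma^{1/2}\Pi\lesssim n^{-2\tau}\rho r$.

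Each of these bounds is $O(n^{-\tau}\rho r)$. There are $O((\log n)^M)$ tuples and $O(\log n)$ values of $r$, so (16) follows.

*Choice of $r$.* Let $\hat r$ be the largest $r\in\mathcal R$ with $\hat F_r\ge r^2/8$, and define

$$\hat W=\min\big(\hat F_{\hat r}^{1/2},\hat r\big).$$

If there is no such $r$, put $\hat W=0$.

Suppose that $w\ge16Z\rho$. The element $r\in\mathcal R$ with $w\le r<2w$ satisfies $\hat F_r\ge r^2/4-r^2/16$, so $\hat r\ge w$. It follows that $w^2\ge\hat r^2/8-Z\rho\hat r\ge\hat r^2/16$, and hence $|\hat W-w|\le Z\rho\hat r/w\le4Z\rho$.

Suppose instead that $w<16Z\rho$. Then either $\hat W\le w$, or $\hat r\ge w$ and $\hat r^2/8\le w^2+Z\rho\hat r$. In both cases $\hat W\lesssim Z\rho$.

Thus $|\hat W-w|\lesssim Z\rho$ always. Together with (11) and (16), this completes the proof. $\square$

**Proof of Lemma 3.** Put $k_i=v_i''$ and $l_i=v_i'+v_i''$. Let $u$ and $T$ be as in (2) for the densities $f_s=f+\sum s_il_i$ and $g_s=g+\sum s_ik_i$, where $f=g+e$. The linearization in $u$ of the equation $g_s(T)\det DT=f_s$ is $\operatorname{div}(A\nabla\,\cdot\,)$, with

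$$A=g_s(T)\operatorname{cof}DT.$$

By (2), $A$ is uniformly elliptic and bounded in $C^\tau$. The linearization is thus an isomorphism from $C^{2+\tau}$ to $C^\tau$ on functions of mean zero. By the implicit function theorem, $u$ depends smoothly on $s$ near $0$. Write $\partial_i=\partial/\partial s_i$. Since $\operatorname{cof}DT$ is divergence-free,

$$\operatorname{div}(A\nabla\partial_iu)=l_i-k_i(T)\det DT=\operatorname{div}\big(Jl_i-\operatorname{cof}DT\,(Jk_i)(T)\big). \tag{20}$$

Let $|x|^2/2+u^*$ be the Legendre transform of $|x|^2/2+u$. The Kantorovich potentials are $-2u$ and $-2u^*$, so

$$\partial_iF=-2\int ul_i-2\int u^*k_i. \tag{21}$$

Differentiating the Legendre transform gives $(\partial_ju^*)(T)=-\partial_ju$. A change of variables and (20) then yield

$$\partial_1\partial_2F=2\int A\nabla\partial_1u\cdot\nabla\partial_2u. \tag{22}$$

For $v_1=v_2=(e,0)$, this is of order $\|e\|_{-1}^2$, by ellipticity. Since $F$ and $DF$ vanish at $(0,g)$, integration along the segment from $(0,g)$ to $(e,g)$ proves the first assertion.

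For $B\subset\{3,\dots,m\}$, write $\partial_B=\prod_{i\in B}\partial_i$, evaluated at $s=0$, and $N_B=\prod_{i\in B}\|v_i\|_{(\mu)}$. We prove by induction on $|B|\ge1$ that

$$\|D^2\partial_Bu\|_{C^\tau}+\mu\|\nabla\partial_Bu\|_{C^\tau}\lesssim N_B. \tag{23}$$

First we record a consequence of (23). Let $k$ have degree at most $2\mu$. The derivative $\partial_{B'}[k(T)]$ is a sum of terms

$$(D^jk)(T)[\nabla\partial_{B_1}u,\dots,\nabla\partial_{B_j}u],$$

one for each partition $B_1,\dots,B_j$ of $B'$. By Bernstein's inequality, $D^j$ costs a factor $C\mu^j$, both in $C^\tau$ and in $L^2$. Composition with $T$ is bounded on both spaces, by (2). So, if (23) holds for all nonempty subsets of $B'$, the powers of $\mu$ cancel and

$$\begin{gathered}\|\partial_{B'}[k(T)]\|_{C^\tau}\lesssim\|k\|_{C^\tau}N_{B'},\qquad\|\partial_{B'}[k(T)]\|_2\lesssim\|k\|_2N_{B'},\\ \|\partial_{B'}\operatorname{cof}DT\|_{C^\tau}+\|\partial_{B'}A\|_{C^\tau}\lesssim N_{B'}.\end{gathered} \tag{24}$$

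These bounds also hold for $B'=\emptyset$.

Now assume (23) for the nonempty proper subsets of $B$. Pick $i\in B$ and apply $\partial_{B\setminus i}$ to (20). We obtain $\operatorname{div}(A\nabla\partial_Bu)=\operatorname{div}Y$, where

$$Y=\partial_{B\setminus i}\big[Jl_i-\operatorname{cof}DT\,(Jk_i)(T)\big]-\sum_{\emptyset\ne B'\subset B\setminus i}\partial_{B'}A\,\nabla\partial_{B\setminus B'}u. \tag{25}$$

By (23) and (24), $\|Y\|_{C^\tau}\lesssim N_B/\mu$. The Schauder estimate for equations in divergence form gives $\|\nabla\partial_Bu\|_{C^\tau}\lesssim N_B/\mu$. (For this estimate and the next one, see Chapters 8 and 6 of Gilbarg and Trudinger (2001).)

Next, apply $\partial_B$ to $g_s(T)\det DT=f_s$. The terms containing $\partial_Bu$ are

$$\operatorname{tr}(A\,D^2\partial_Bu)+\det DT\,(\nabla g)(T)\cdot\nabla\partial_Bu.$$

The second of these is $O(N_B)$ in $C^\tau$, by the bound just proved and because $\|\nabla g\|_{C^\tau}\lesssim\mu$. All the remaining terms involve $u$ only through proper subsets of $B$. They are $O(N_B)$ in $C^\tau$ by the argument for (24). The Schauder estimate in nondivergence form now gives $\|D^2\partial_Bu\|_{C^\tau}\lesssim N_B$, which proves (23).

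Finally, for $i\in\{1,2\}$ and $B\subset\{3,\dots,m\}$, we have

$$\|\nabla\partial_B\partial_iu\|_2\lesssim\|v_i\|_{-1}N_B.$$

This follows by induction from (25), with $B\cup\{i\}$ in place of $B$, from (24), and from the energy estimate $\|\nabla\partial_B\partial_iu\|_2\lesssim\|Y\|_2$. Applying $\partial_3\cdots\partial_m$ to (22) and using the Cauchy–Schwarz inequality finishes the proof. $\square$

**Proof of Lemma 4.** For $0<t\le1$, let

$$U_t(x)=\min_{x'}\Big\{u(x')+\frac{|x-x'|^2}{2t}\Big\},\qquad V_t=\nabla u\circ(\mathrm{id}+t\nabla u)^{-1}.$$

Then $U_{0+}=u$, $U_1=-u^*$ and $\partial_tU_t=-|V_t|^2/2$. Hence, by (21),

$$DF(e,g)[(0,k)]=-2\int(u+u^*)k=-\int_0^1\!\!\int|V_t|^2k\,dx\,dt.$$

By (2) and Lemma 3, $\|V_t\|_{C^{1+s}}\lesssim1$ and $\|V_t\|_2\lesssim\|\nabla u\|_2\lesssim\|e\|_{-1}$, uniformly in $t$. Put $\bar V_t=S_{\mu/4}V_t$. The spectrum of $|\bar V_t|^2$ lies in $\{|z|<\mu\}$, so this function is orthogonal to $k$. Therefore

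$$\Big|\int|V_t|^2k\Big|\le\|V_t-\bar V_t\|_2\,\|V_t+\bar V_t\|_2\,\|k\|_\infty\lesssim\mu^{-1-s}\|e\|_{-1}\|k\|_\infty.\qquad\square$$

## 5. Adaptive estimation of $W_p(f,g)$

The estimators above depend on $\alpha$ but not on $L$. The method of Lepski (1990) removes the dependence on $\alpha$.

**Theorem 3.** *For each $1\le p<\infty$ there are estimators $\tilde W_n$, depending only on $p$ and $d$, such that for all $\alpha>0$ and $L>1$,*

$$\sup_{f,g\in\mathcal F_\alpha(L)}E|\tilde W_n-W_p(f,g)|\le n^{-\gamma_p(\alpha)+o(1)}.$$

**Proof.** The function $\gamma_p$ is continuous and nondecreasing, with limit $1/2$ at infinity. Given $\varepsilon>0$, choose $\varepsilon=\alpha_1<\dots<\alpha_k$ such that $\gamma_p(\alpha_{j+1})-\gamma_p(\alpha_j)\le\varepsilon$ and $\gamma_p(\alpha_k)\ge1/2-\varepsilon$. Put $r_j=n^{-\gamma_p(\alpha_j)+2\varepsilon}$.

By Theorems 1 and 2 and Markov's inequality, there is a bounded estimator whose error on $\mathcal F_{\alpha_j}(L)$ exceeds $r_j$ with probability $O(n^{-\varepsilon})$. Let $T_j$ be the median of a large fixed number of copies of it, computed from disjoint subsamples. The error of $T_j$ exceeds $r_j$ with probability $O(n^{-2})$. Define

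$$\hat\jmath=\max\{j:|T_j-T_i|\le2r_i\text{ for all }i\le j\}.$$

Let $\alpha\ge\varepsilon$, and let $j$ be the largest index with $\alpha_j\le\alpha$. We have $\mathcal F_\alpha(L)\subset\mathcal F_{\alpha_i}(L')$ for all $i\le j$, with $L'$ depending only on $\alpha$, $L$ and $d$. Thus, with probability $1-O(n^{-2})$, we have $|T_i-W_p(f,g)|\le r_i$ for all $i\le j$. On this event $\hat\jmath\ge j$, and

$$|T_{\hat\jmath}-W_p(f,g)|\le3r_j\le3n^{-\gamma_p(\alpha)+3\varepsilon}.$$

For $\varepsilon=1/l$, choose $n_l>n_{l-1}$ so large that, for $n\ge n_l$ and $L'\le l$, the exceptional event contributes at most $1/n$ to the risk. Let $\tilde W_n$ be the estimator $T_{\hat\jmath}$ built with $\varepsilon=1/l$ when $n_l\le n<n_{l+1}$. $\square$
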